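\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{proviso}{Proviso}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{dv}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\up}{\operatorname{up}}

\title{Characterising Testability on Minor-Free Graphs\\ without a Degree Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On planar graphs of bounded degree, every property is testable with a constant number of queries (Newman, Sohler STOC 2011). Without the degree bound this is false. In the random neighbour model, the properties of arbitrary planar graphs that are testable with \emph{one-sided} error were characterised in (Czumaj, Sohler FOCS 2019). Far less is known for two-sided error, where even induced subgraph freeness has only recently been shown testable on outerplanar graphs.

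In this paper we characterise the properties that are testable with \emph{two-sided} error in this model, on every proper minor-closed class. Our main theorem extends the local-global theorem of Newman and Sohler to arbitrary degrees: a constant number of queries determines the input up to $\epsilon n$ edges and the sizes of its nested clusters. A property is testable if and only if it is insensitive to these sizes. It follows that on minor-free graphs every hereditary property is testable in constant time, and that the distance to a monotone property, and hence the maximum cut, can be estimated in constant time.

We also show that in the stronger adjacency list model every property of minor-free graphs is testable with $o(n)$ queries, and that no bound $n^{1-a}$ with fixed $a>0$ holds, even for tree-width two.
\end{abstract}

\section{Introduction}
A property tester inspects a few random places of a large graph, and decides whether the graph has a given property or is far from having it. In any model of testing, the basic question is which properties can be handled with a number of queries that does not grow with the input. For dense graphs, Alon, Fischer, Newman and Shapira~\cite{AFNS} answered it in terms of regular partitions. For graphs of bounded degree~\cite{GR} it is open in general. On hyperfinite classes, such as planar graphs of bounded degree, Newman and Sohler~\cite{NS} showed that \emph{every} property is testable. The reason is a local-global theorem: two such graphs with the same number of vertices and similar local statistics are close to being isomorphic.

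Adler and Harwath~\cite{AH} and Adler and Fahey~\cite{AF} used this theorem to build fast testers for monadic second-order logic with counting, on inputs of bounded degree and tree-width. Adler and Fahey reach constant running time, for a distance that allows vertex modifications, by comparing the sampled statistics with a finite list of representatives. They name the characterisation of the testable properties as a goal for further work.

All of this depends on the degree bound, which already excludes stars. For sparse graphs of arbitrary degree we use the \emph{random neighbour model}~\cite{CMOS,CS}. Here a tester may sample a vertex, or a neighbour of a vertex that it has seen, and a graph on $n$ vertices is \emph{$\epsilon$-far} from a property if more than $\epsilon n$ edge modifications are needed to obtain it. In this setting the local-global theorem fails. A constant number of queries cannot distinguish a union of many large stars from a union of many stars that are three times as large, although the two graphs are far apart.

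\textbf{Our contributions.}
We show that on minor-free graphs, nested versions of this example are the only obstruction. We introduce \emph{templates}, which are finite descriptions of graphs made of nested clusters. A cluster is either a small graph, or it consists of a few \emph{hubs} and a large number of much smaller clusters. A template fixes how the clusters are attached to the hubs, and in which proportions the different types of clusters occur. It leaves the sizes of the large clusters open. The graphs that it describes are its \emph{realisations}.

Our main theorem (Theorem~\ref{thm:main}) says that minor-free graphs with similar local statistics become realisations of \emph{the same} template after deleting $\epsilon n$ edges. It has the following consequences on every proper minor-closed class.
\begin{itemize}
\item A template for the input can be found in constant time (Corollary~\ref{cor:learn}).
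\item A property is testable if and only if it is \emph{scale-invariant}: whenever one realisation of a template is very close to the property, all realisations with the same number of vertices are close to it (Theorem~\ref{thm:char}). There is a similar characterisation of the estimable parameters (Theorem~\ref{thm:param}).
\item Every hereditary property is testable in constant time. The distance to a monotone property and the size of a maximum cut can be estimated up to $\epsilon n$ in constant time (Corollary~\ref{cor:minor}).
\end{itemize}
The main theorem and the characterisations hold on every class that is closed under deleting edges and whose tree-width can be made bounded by deleting $\epsilon n$ edges. So they include the testability of all properties on hyperfinite classes. Our proof uses compactness, and it gives no explicit dependence on $\epsilon$.

One may ask whether a stronger oracle would make all properties easy again. In the adjacency list model, which reveals degrees, every property of forests~\cite{KY} and of outerplanar graphs~\cite{BKN} is testable with polylogarithmically many queries. We show that this does not extend to planar graphs. On minor-free graphs $o(n)$ queries always suffice, but for every $a>0$ some property of graphs of tree-width two needs $n^{1-a}$ queries (Theorem~\ref{thm:list}).

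\textbf{Our techniques.}
The proof of Newman and Sohler cuts both graphs into pieces of bounded size. No such partition exists here, and we proceed in three different steps. First, a regularity lemma approximates each graph $H$ by a realisation of some template (Lemma~\ref{lem:reg}). Second, we record this approximation as a colouring of $H$, and transfer the colouring to any graph $G$ with the same statistics (Theorem~\ref{thm:transfer}). Third, we show that a graph with the coloured statistics of a template is close to a realisation of it (Lemma~\ref{lem:stab}).

The second step is the central one. For each short exploration of $G$ we guess the colours, using their conditional distribution in $H$. The difficulty is to make the guesses consistent, because a hub lies on unboundedly many explorations, which sample it with different biases. We show that any finitely many typical explorations of a realisation can be continued until they have seen the same subgraph \emph{and have queried each vertex equally often} (Lemma~\ref{lem:amalg}). At that point their biases agree, and all guesses are marginals of one random colouring.

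Several ingredients have predecessors. Passing a decomposition between graphs through conditional expectations goes back to Schramm~\cite{Sch}; see also~\cite{Lov}. For hyperfinite graphs of bounded degree, local statistics are known to determine coloured statistics~\cite{Elek,HLS}. That the probability of an exploration depends only on counts is the partial exchangeability of Diaconis and Freedman~\cite{DF}. Ne\v{s}et\v{r}il and Ossona de Mendez~\cite{NO} describe limits of graphs of bounded tree-depth by measured trees, for first-order convergence, and our templates are similar in spirit.

\subparagraph*{Further related work.}
On planar graphs of arbitrary degree, bipartiteness is testable~\cite{CMOS}. Czumaj and Sohler~\cite{CS} showed that one-sided testability on minor-free graphs amounts to testing for finitely many forbidden subgraphs. Esperet and Norin~\cite{EN} proved that all monotone properties are testable on these classes, and Levi and Shoshan~\cite{LS} treated Hamiltonicity. Lachish et al.~\cite{LLNR} characterise one-sided testability on graphs of bounded degeneracy. The closest result on hereditary properties is due to Peng and Yu~\cite{PY}. They test induced $H$-freeness on outerplanar graphs with $\epsilon^{-O_H(1)}$ queries, show that two-sided error is necessary, and explain why their decomposition does not extend to planar graphs. For dense graphs, all hereditary properties are testable by a theorem of Alon and Shapira~\cite{AS}.

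\subparagraph*{Organisation.}
Section~\ref{sec:prelim} fixes the terminology. Section~\ref{sec:templates} defines templates and proves the transfer theorem. Section~\ref{sec:main} contains the main theorem and its consequences. The symbol $(\ast)$ marks a statement that is proved in the appendix.

\section{Preliminaries}\label{sec:prelim}
\subparagraph*{Graphs.}
Graphs are simple, and finite unless stated otherwise. We write $|G|$ and $\|G\|$ for the numbers of vertices and edges of $G$. If $|G|=|H|=n$, then $\dist(G,H)$ is the least number of edge insertions and deletions that make $G$ isomorphic to $H$. The graphs are \emph{$\epsilon$-close} if $\dist(G,H)\le\epsilon n$. For a property $\PP$, that is, a class of graphs closed under isomorphism, $\dist(G,\PP)$ is the least distance from $G$ to a member of $\PP$ on $|G|$ vertices ($\infty$ if there is none). We call $G$ \emph{$\epsilon$-close} to $\PP$ if this is at most $\epsilon|G|$, and \emph{$\epsilon$-far} otherwise. A property is \emph{hereditary} if it is closed under induced subgraphs, and \emph{monotone} if it is closed under subgraphs. An \emph{embedding} is an injective homomorphism. A \emph{colouring} is any map from the vertices and edges to a fixed finite set.

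In a rooted tree, a node is \emph{below} $s$ if it is $s$ or a descendant of $s$. Two nodes are \emph{comparable} if one is below the other. A graph $G$ has \emph{tree-depth} at most $k$ if there is a rooted forest on $V(G)$ with at most $k$ levels in which the ends of every edge are comparable.

\subparagraph*{Fragile classes.}
We call a class \emph{fragile} if for every $\epsilon>0$ there is a $k$ such that each member $G$ has tree-depth at most $k$ after deleting at most $\epsilon|G|$ suitable edges. \emph{Hyperfinite} classes, where one asks for components of size at most $k$, are fragile. We use two known results.

\begin{theorem}[\cite{DeVos,DS}]\label{thm:known}
Let $a\ge 2$ be an integer.
\begin{enumerate}
\item For every proper minor-closed class there is a $t$ such that the edges of each member can be partitioned into $a$ sets, where deleting any one of the sets leaves tree-width at most~$t$.
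\item For every $t$ there is a $k$ such that each graph $G$ of tree-width at most $t$ has a random vertex set $Z$, containing each vertex with probability at most $1/a$, for which $G-Z$ always has tree-depth at most $k$.
\end{enumerate}
\end{theorem}

Graphs in a proper minor-closed class have bounded degeneracy, and the expected number of edges meeting $Z$ is at most $2\|G\|/a$. Hence every proper minor-closed class is fragile, and tree-depth can be replaced by tree-width in the definition.

\begin{proviso}
Throughout, $\CC$ is a fragile class that is closed under isomorphism and under deleting edges, and $\epsilon\in(0,1]$.
\end{proviso}

In a graph of tree-depth $k$, a vertex set $X$ spans at most $k|X|$ edges. This gives the following facts about the graphs $G\in\CC$, of which the third follows from the first two.
\begin{description}
\item[(S1)] There is a constant $\Delta$ with $\|G\|\le\Delta|G|$.
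\item[(S2)] For every $\epsilon$ there is a $\delta>0$ such that any set of at most $\delta|G|$ vertices spans at most $\epsilon|G|$ edges.
\item[(S3)] For every $\epsilon$ there is a $D$ such that at most $\epsilon|G|$ edges have both ends of degree greater than~$D$.
\end{description}

\subparagraph*{Property testing.}
An algorithm can make a \emph{query} at the symbol $*$, which returns a uniformly random vertex, or at a vertex it has received, which returns a uniformly random neighbour. A query at an isolated vertex, or at $\bot$, returns $\bot$. Answers can be compared for equality. (Access to vertex labels $1,\dots,n$ would not change what is testable, as the labels may be permuted at random.)

An \emph{$\epsilon$-tester} for $\PP$ on $\CC$ receives $|G|$ and query access to $G\in\CC$. With probability at least $2/3$, it accepts if $G\in\PP$ and rejects if $G$ is $\epsilon$-far from $\PP$. We do not assume $\PP\subseteq\CC$, so both usual conventions for the distance are covered. We call $\PP$ \emph{testable} on $\CC$ if for every $\epsilon$ there is an $\epsilon$-tester whose number of queries is bounded independently of $G$. A graph parameter $f$ is \emph{Lipschitz} if one edge modification changes it by at most $1$. It is \emph{estimable} on $\CC$ if for every $\epsilon$ there is an algorithm, not given $|G|$, that makes a bounded number of queries and returns $f(G)/|G|\pm\epsilon$ with probability at least $2/3$.

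\subparagraph*{Runs and patterns.}
A \emph{scheme} of length $q$ assigns to each $j\in\{1,\dots,q\}$ an index $0\le\pi(j)<j$. A \emph{run} of it is a sequence $v_0=*,v_1,\dots,v_q$, where $v_j$ is a possible answer to a query at $v_{\pi(j)}$. The \emph{pattern} of the run records the scheme, which answers are equal, and which are $\bot$. In a coloured graph it also records the colours of the answers and of the traversed edges. Runs and patterns without $\bot$ are \emph{proper}. Let $p_G(x)$ be the probability that a random run of the scheme of $x$ has pattern $x$. Let $\dv_q(G)$ be the vector of these probabilities for all uncoloured patterns of length at most $q$. We use three observations.
\begin{description}
\item[(P1)] Each $p_G(x)$ is a fixed linear combination of probabilities of proper patterns. (Drop the queries at $\bot$, and write each answer $\bot$ as the complement of all other answers.)
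\item[(P2)] Each product $p_G(x)p_G(y)$ is a fixed sum of pattern probabilities. (Run the two schemes one after the other.)
\item[(P3)] An algorithm making $r$ queries can be simulated from the pattern of a single scheme, the complete $r$-ary tree of depth $r$. Conversely, $\dv_q(G)$ can be estimated in constant time, to any fixed accuracy and confidence, by repeating runs.
\end{description}
We also use runs \emph{started from} a given tuple of vertices. These may query the given vertices as well as $*$, and their patterns include equalities with the given vertices. Both (P1) and (P2) remain true for them.

\subparagraph*{Limits.}
To avoid passing to subsequences, we fix a free ultrafilter on $\mathbb N$. Limits over $i$, the notation $o(\cdot)$ in proofs about sequences, and the phrase `almost all $i$' refer to it. So every bounded real sequence converges, and every sequence of measures of mass at most $1$ on a compact metric space converges weakly. Two sequences $(G_i)$ and $(H_i)$ of (coloured) graphs are \emph{indistinguishable} if $\lim p_{G_i}(x)=\lim p_{H_i}(x)$ for all (coloured) patterns $x$.

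\begin{lemma}[$\ast$]\label{lem:runs}
Let $G$ have $n$ vertices, and fix a scheme of length $q$.
\begin{enumerate}
\item In a random run, $\Pr[v_j=v]\le\max\{1,\deg v\}/n$ for every $j$ and every vertex $v$.
\item If $G'$ has the same vertices as $G$ and differs from it in at most $\delta n$ edges, then the random runs in $G$ and $G'$ have total variation distance at most $2q\delta$.
\item If two coloured sequences in $\CC$ are indistinguishable, they remain so after deleting all edges of a given colour.
\end{enumerate}
\end{lemma}

\subparagraph*{Model of computation.}
As in~\cite{AF}, queries and elementary operations have unit cost, and there is one algorithm for each $\epsilon$. It may contain a finite table that depends on $\epsilon$, but not on the size of the input, whenever we claim constant time.

\section{Templates}\label{sec:templates}

\begin{definition}[Template]
A \emph{template} $\tau$ consists of a finite rooted tree $T$ with at least two nodes, a weight $w(\ell)>0$ for each leaf $\ell$, and a graph $B$ whose vertices are partitioned into \emph{bags} $B_t$, $t\in T$. Only the bag of the root may be empty. Vertices in the bags of leaves are \emph{light}, and the other vertices are \emph{hubs}. Let $B^t$ be the subgraph induced by the bags of the nodes below $t$. We require:
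\begin{description}
\item[(T1)] Every edge has a light end, and its ends lie in bags of comparable nodes.
\item[(T2)] No hub is isolated, and $B^t$ is connected for every node $t$ other than the root.
\end{description}
An \emph{idle leaf} is a child of the root whose bag consists of one isolated vertex.
\end{definition}

\begin{definition}[Realisation]
An \emph{expansion} of $\tau$ is a rooted tree $S$ with a map $s\mapsto\bar s$ to $T$ that takes the root to the root, leaves to leaves, and children of $s$ to children of $\bar s$. We call $\bar s$ the \emph{type} of $s$. The graph $\tau[S]$ has a vertex $(s,b)$ \emph{at} $s$ for each $b\in B_{\bar s}$. Two vertices $(s,b)$ and $(s',b')$ are adjacent if $bb'\in E(B)$ and $s,s'$ are comparable. We call $b$ the \emph{sort} of $(s,b)$, and we call $(s,b)$ light or a hub if $b$ is.

Let $S$ be finite, and let $N_\ell(s)$ be the number of leaves of type $\ell$ below $s$. For $\eta\in(0,1]$, a graph isomorphic to $\tau[S]$ is an \emph{$\eta$-realisation} of $\tau$ if for all $s\in S$ and all leaves $\ell,\ell'$ below $\bar s$,
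\begin{description}
\item[(R1)] $N_\ell(s)/w(\ell)\le(1+\eta)\,N_{\ell'}(s)/w(\ell')$, and
\item[(R2)] $N_\ell(s)\le\eta\,N_\ell(s')$, if $s$ has a parent $s'$.
\end{description}
A sequence $(G_i)$ \emph{realises} $\tau$ if almost all $G_i$ are $\eta_i$-realisations, where $\eta_i\to0$.
\end{definition}

By (R2), every inner node has at least $1/\eta$ leaves below it. So the hubs are an $O(\eta)$ fraction of the vertices. Here and below, constants in $O(\eta)$ may depend on $\tau$ and on the length of the runs considered.

\begin{example}\label{ex:stars}
Let $T$ be a path on three nodes with bags $\emptyset,\{a\},\{b\}$, listed from the root, and let $ab$ be the only edge. The $\eta$-realisations are the unions of stars in which each star has at least $1/\eta$ leaves, and at most an $\eta$ fraction of all leaves. Now put a hub $c$ into the bag of the root and add the edge $bc$. The realisations become planar graphs in which one vertex is joined to many others, each time by many paths of length two.
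\end{example}

The first lemma says that templates describe all graphs in $\CC$.

\begin{lemma}[Regularity, $\ast$]\label{lem:reg}
Let $G_i\in\CC$ with $|G_i|\to\infty$. For every $\epsilon$ there are a template $\tau$ with an idle leaf and spanning subgraphs $G_i'\subseteq G_i$, such that $(G_i')$ realises $\tau$ and $\|G_i\|-\|G_i'\|\le\epsilon|G_i|$ for almost all $i$.
\end{lemma}

Next we describe what the oracle sees in a realisation. For this purpose we treat $*$ as an additional hub at the root, whose neighbours are all the light vertices; it is never an answer and does not count towards their degrees. A run has \emph{entered} a node $s$ if $s$ is the root, or if some answer lies at a node below $s$. A proper run is \emph{generic} if every query at a hub at a node $s$ is answered by a light vertex below a child of $s$ that had not been entered before. A \emph{sorted} pattern is a pattern for the colouring of the vertices by their sorts.

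For $b\in B_\ell$ put $w(b)=w(\ell)$. For a neighbour $b$ of $a$, let $\omega(a,b)=1/\deg_B a$ if $a$ is light, and let $\omega(a,b)=w(b)/\sum_{b'\sim a}w(b')$ if $a$ is a hub.

\begin{lemma}\label{lem:generic}
Let $G$ be an $\eta$-realisation of $\tau$.
\begin{enumerate}
\item The sorted pattern of a generic run is determined by its scheme and the sorts of its answers.
\item Extend a generic run in $G$ by a query at a vertex of sort $a$, and let $b$ be a neighbour of $a$. With probability $\omega(a,b)+O(\eta)$, the answer has sort $b$ and the run stays generic.
\item The proper runs of a scheme that are not generic have probability $O(\eta)$. For every sorted or uncoloured pattern $x$ we have $p_G(x)=p_\tau(x)+O(\eta)$, where $p_\tau(x)$ does not depend on $G$. If $x$ is the sorted pattern of a generic run, then $p_\tau(x)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
A light vertex has exactly one neighbour of each possible sort, and a query at it enters no new node. A generic answer at a hub at $s$ adds a new path from $s$ to a leaf to the tree of entered nodes, and the types on this path are determined by the sort of the answer. This proves 1 by induction.

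A hub $(s,a)$ has exactly $N_\ell(s)$ neighbours of sort $b$, for each neighbour $b\in B_\ell$ of $a$. By (R1) the sort of the answer has the stated distribution. By (R2), the answer lies below a given child of $s$ with probability at most $\eta$. A query at $*$ returns a hub with probability $O(\eta)$. This proves 2. Part 3 follows by multiplying these probabilities and using (P1).
\end{proof}

The statistics $p_\tau$ also force the structure of $\tau$.

\begin{lemma}[Stability, $\ast$]\label{lem:stab}
Let $\tau$ be a template with an idle leaf. Let $K_i\in\CC$ be graphs with $|K_i|\to\infty$ whose vertices are coloured by sorts of $\tau$, such that $p_{K_i}(x)\to p_\tau(x)$ for all sorted patterns $x$. Then one can delete $o(|K_i|)$ edges from $K_i$ to obtain a sequence that realises $\tau$.
\end{lemma}

The \emph{shape} of a proper run is the pair $(F,m)$, where $F$ is the graph formed by the answers and the traversed edges, and $m(v)$ is the number of queries at $v\in V(F)\cup\{*\}$. In any graph $G$, the runs with the same uncoloured pattern correspond to the embeddings $\phi\colon F\to G$. The run corresponding to $\phi$ has probability
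\begin{equation}\label{eq:nu}
\nu_G(\phi)=|G|^{-m(*)}\prod_{v\in V(F),\ m(v)>0}\deg_G(\phi(v))^{-m(v)}.
\end{equation}
This depends only on the shape, which is the reason for the next lemma. Let $U_\tau$ be the graph of the infinite expansion in which every inner node has countably infinitely many children of each possible type. Every realisation of $\tau$ can be regarded as a subgraph of $U_\tau$.

\begin{lemma}[Amalgamation]\label{lem:amalg}
Any finitely many generic runs in $U_\tau$ can be extended to generic runs that all have the same shape, that is, the same subgraph $F\subseteq U_\tau$ and the same function $m$.
\end{lemma}
\begin{proof}
Runs with the same shape have the same generic continuations. So it suffices to treat two runs.

For an inner node $t\in T$, let $I_t$ be the bipartite graph between the hubs in $B_t$ (including $*$ if $t$ is the root) and the children of $t$, where $a$ is adjacent to $t'$ if $a$ has a neighbour in $B^{t'}$. By (T1) and (T2), $I_t$ is connected. If $a$ is adjacent to $t'$, a run that has seen $(s,a)$ can use one query there to enter any new child of $s$ of type $t'$.

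Call a run \emph{complete at $s$} if it has entered $s$, every entered node below $s$ has an entered child of each possible type, and all edges incident with vertices at entered leaves below $s$ have been traversed. Such a run has seen all vertices at entered nodes below $s$. It has also seen every hub at an ancestor of $s$ whose sort has a neighbour in $B^{\bar s}$. We prove two statements by induction on the height of $s$. In both, the extensions are generic and only query vertices at nodes below $s$.

\emph{(a) A run that has entered $s$ can be made complete at $s$.}
For a leaf this holds because its bag is connected. Let $s$ be an inner node. If $s$ is not the root, the first answer below $s$ was light, so a child of $s$ has been entered. If $s$ is the root, the hub $*$ is available. Complete the run at every entered child. As long as a seen hub at $s$ is adjacent in $I_{\bar s}$ to a type of child that has not been entered, enter such a child and complete the run there. Since $I_{\bar s}$ is connected, all types are reached.

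\emph{(b) Two runs that have entered $s$ can be made complete at $s$, in such a way that below $s$ they have entered the same nodes and have queried every vertex equally often.}
First apply (a) to both. For a leaf, add queries to equalise the counts. (An isolated vertex is not queried by either run.) For an inner node, let each run enter the children of $s$ that only the other has entered.

Every query at a hub at $s$ enters exactly one new child of $s$. Conversely, every entered child was entered in this way, except for the first one when $s$ is not the root. Indeed, a generic query at a hub strictly above $s$ cannot be answered below $s$ once $s$ has been entered. So both runs have now made the same total number of queries at the hubs at $s$.

Suppose the first run has made more queries than the second at $(s,a)$, and fewer at $(s,a')$. Take a path $a=a_0,t_1,a_1,\dots,t_r,a_r=a'$ in $I_{\bar s}$. For each $j$ choose a new child of type $t_j$. Enter it from $(s,a_j)$ in the first run, and from $(s,a_{j-1})$ in the second. The discrepancies at $a$ and $a'$ shrink by one, the other discrepancies do not change, and the runs still have the same entered children. Repeat until the counts agree at all hubs at $s$. Then apply (b) to every entered child, which does not affect these counts.

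The lemma is statement (b) for the root.
\end{proof}

\begin{theorem}[Transfer]\label{thm:transfer}
Let $G_i\in\CC$ with $|G_i|\to\infty$, and let $(H_i)$ be indistinguishable from $(G_i)$. For any colourings of the $H_i$ with a fixed finite set of colours, there are colourings of the $G_i$ such that the coloured sequences are indistinguishable.
\end{theorem}
\begin{proof}
For a finite set $X$ and an injection $\phi\colon X\to V(G)$, let the \emph{profile} $\pr_G(\phi)$ be the family of the probabilities of all uncoloured patterns started from $\phi$. Let $\Theta_X$ be the closure of the set of all profiles in the product topology. It is a compact metrisable space. By (P2) and the Stone--Weierstrass theorem, the linear combinations of coordinates are dense among the continuous functions on $\Theta_X$. So a finite measure on $\Theta_X$ is determined by the integrals of the coordinates.

Let $(F,m)$ be a shape and $\Theta=\Theta_{V(F)}$. Let $\alpha$ be the limit of the images of the measures $\nu_{G_i}$ of~\eqref{eq:nu} under $\pr_{G_i}$. The integral of a coordinate against such an image is a pattern probability of $G_i$. Hence the sequence $(H_i)$ gives the same limit $\alpha$. For a colouring $c$ of $F$, define $\beta_c$ in the same way from $H_i$, using only the embeddings that induce the colouring $c$. Then $\sum_c\beta_c=\alpha$. We choose Borel densities
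\[h_c=\frac{d\beta_c}{d\alpha}\qquad\text{with } h_c\ge0\text{ and }\sum_c h_c=1.\]

Fix $q\in\mathbb N$ and $\delta\in(0,1]$. Lemma~\ref{lem:reg} gives spanning subgraphs $G_i'\subseteq G_i$ that miss at most $\delta|G_i|$ edges and realise a template $\tau$. Let $\rho$ be a generic run in $U_\tau$ with shape $(F,m)$. Restrict $\nu_{G_i'}$ to the embeddings $F\to G_i'$ that preserve sorts, and let $\gamma_\rho$ be the limit of its images under $\pr_{G_i}$. Note that the embedding is sampled in $G_i'$, whereas its profile is taken in $G_i$. By Lemma~\ref{lem:generic}, $\gamma_\rho(\Theta)>0$.

\begin{claim}\label{cl:ac}
$\gamma_\rho$ is absolutely continuous with respect to $\alpha$.
\end{claim}
\begin{proof}
Let $r$ be the length of $\rho$, and let $L\ge1$. Call a vertex $v$ \emph{bad} if $0<L\deg_{G_i'}v<\deg_{G_i}v$. By Lemma~\ref{lem:runs}.1 and (S1), a run of length $r$ in $G_i'$ meets a bad vertex with probability at most $2r\Delta/L$. Embeddings that avoid bad vertices satisfy $\nu_{G_i'}(\phi)\le L^r\nu_{G_i}(\phi)$. So $\gamma_\rho$ is at most $L^r\alpha$ plus a measure of mass at most $2r\Delta/L$. Now let $L$ grow.
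\end{proof}

We can therefore define a probability distribution on the colourings of $F$ by
\[\kappa_\rho(c)=\frac{1}{\gamma_\rho(\Theta)}\int h_c\,d\gamma_\rho .\]
It depends only on the shape of $\rho$ and the sorts of its vertices, and it is preserved by isomorphisms of these data.

\begin{claim}\label{cl:cons}
If a generic run $\rho^+$ extends $\rho$, then the marginal of $\kappa_{\rho^+}$ on $F$ is $\kappa_\rho$.
\end{claim}
\begin{proof}
Mark the objects belonging to $\rho^+$ by a plus sign. Restriction of tuples induces a continuous map $\res\colon\Theta^+\to\Theta$. For a colouring $c$ of $F$, let $\beta_c^+$ and $h_c^+$ be the sums of the measures and of the densities over all colourings of $F^+$ that extend $c$.

Let $g$ be a coordinate of $\Theta^+$. Let $\hat g$ be the coordinate of $\Theta$ for the pattern that first continues $\rho$ to $\rho^+$ and then follows the pattern of $g$. In every graph $G$, and for every embedding $\phi$ of $F$,
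\[\sum_{\phi^+\text{ extending }\phi}\nu^+_G(\phi^+)\,g(\pr_G(\phi^+))=\nu_G(\phi)\,\hat g(\pr_G(\phi)).\]
In the limit, $\res$ maps the measure $g\alpha^+$ to $\hat g\alpha$, and $g\beta_c^+$ to $\hat g\beta_c$. Hence
\[\int g\,d\beta_c^+=\int\hat g\,d\beta_c=\int\hat g\,h_c\,d\alpha=\int g\cdot(h_c\circ\res)\,d\alpha^+ .\]
This holds for all $g$, so $h_c^+=h_c\circ\res$ almost everywhere for $\alpha^+$. By Claim~\ref{cl:ac}, the equality also holds almost everywhere for $\gamma_{\rho^+}$.

By Lemma~\ref{lem:generic}, all generic runs in $G_i'$ with the sorted pattern of $\rho$ continue to the sorted pattern of $\rho^+$ with the same probability, up to $o(1)$. The other runs with the sorted pattern of $\rho$ have probability $o(1)$. So $\res$ maps $\gamma_{\rho^+}$ to a constant multiple of $\gamma_\rho$. Integrating $h_c^+=h_c\circ\res$ and normalising proves the claim.
\end{proof}

We now colour $G_i$. Regard $G_i'$ as a subgraph of $U_\tau$, and apply Lemma~\ref{lem:amalg} to \emph{all} generic runs of length at most $q$ in $G_i'$. Their extensions have a common shape, and thus a common distribution $\kappa$. Draw a colouring from $\kappa$, restrict it to $G_i'$, and colour the rest of $G_i$ arbitrarily. By Claim~\ref{cl:cons}, the colours on each of these runs $\rho$ have distribution exactly $\kappa_\rho$.

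Let $x$ be a proper uncoloured pattern of length at most $q$ with shape $(F,m)$, and let $c$ be a colouring of $F$. Together they form a coloured pattern $(x,c)$. Choose one generic run $\rho$ for each sorted pattern of a generic run that has underlying pattern $x$, and put $\gamma=\sum_\rho\gamma_\rho$. Non-generic proper runs in $G_i'$ have probability $o(1)$, so
\[\lim\mathbb E\,p_{G_i'}(x,c)=\sum_\rho\gamma_\rho(\Theta)\,\kappa_\rho(c)=\int h_c\,d\gamma,
\qquad\text{while}\qquad \lim p_{H_i}(x,c)=\int h_c\,d\alpha .\]
For the same reason, $\gamma$ is the limit of the images of the unrestricted measures $\nu_{G_i'}$ under $\pr_{G_i}$. By Lemma~\ref{lem:runs}.2, the integrals of a function $\Theta\to[0,1]$ against $\gamma$ and $\alpha$ differ by at most $2q\delta$. This holds for continuous functions, and hence for Borel functions. Using Lemma~\ref{lem:runs}.2 once more,
\[\bigl|\lim\mathbb E\,p_{G_i}(x,c)-\lim p_{H_i}(x,c)\bigr|\le4q\delta .\]

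By (P2), this also controls the second moments for proper coloured patterns $y$ of length at most $q/2$. So $\lim\mathbb E\,(p_{G_i}(y)-p_{H_i}(y))^2=O(\delta)$, with a constant that depends only on $q$ and the number of colours. As $q$ and $\delta$ were arbitrary, for every $r$ almost all $G_i$ have a colouring with $|p_{G_i}(y)-p_{H_i}(y)|\le1/r$ for all proper $y$ of length at most $r$. For each $i$, use the largest $r\le i$ for which such a colouring exists. The theorem follows by (P1).
\end{proof}

\section{Main Results}\label{sec:main}
We first prove the local-global theorem. The two graphs in it may have different numbers of vertices, and the accuracy of the realisation may depend on the template.

\begin{theorem}\label{thm:main}
Let $\epsilon\in(0,1]$, and let $\eta(\tau)\in(0,1]$ be given for every template $\tau$. There are $q,n_0\in\mathbb N$ and $\lambda>0$ such that for every $H\in\CC$ with $|H|\ge n_0$ there is a template $\tau$ with the following property. Every $G\in\CC$ with
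\[|G|\ge n_0\quad\text{and}\quad\|\dv_q(G)-\dv_q(H)\|_1\le\lambda\]
can be turned into an $\eta(\tau)$-realisation of $\tau$ by deleting at most $\epsilon|G|$ edges.
\end{theorem}
\begin{proof}
Suppose not. For $q=n_0=i$ and $\lambda=1/i$, let $H_i$ be a graph for which no template works. Let $D$ be given by (S3) for $\epsilon/2$, and let $\delta=\epsilon/(8D)$. By Lemma~\ref{lem:reg}, deleting at most $\delta|H_i|$ edges from $H_i$ gives a sequence that realises a template $\tau$ with an idle leaf. Let $G_i$ be a graph showing that this $\tau$ does not work for $H_i$. Then $(G_i)$ and $(H_i)$ are indistinguishable.

Colour the vertices of $H_i$ by their sorts, the deleted edges red, and the other edges blue. Transfer this colouring to $G_i$ by Theorem~\ref{thm:transfer}. In $H_i$, one step from a random vertex uses a red edge with probability at most $2\delta$. In $G_i$ this probability is therefore at most $2\delta+o(1)$, and each red edge with an end of degree at most $D$ contributes at least $1/(D|G_i|)$ to it. So the number of red edges of $G_i$ is at most
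\[\bigl(\epsilon/2+2\delta D+o(1)\bigr)|G_i|=\bigl(3\epsilon/4+o(1)\bigr)|G_i|.\]
Delete them to obtain $K_i$. By Lemmas~\ref{lem:runs}.3 and~\ref{lem:generic}, $p_{K_i}(x)\to p_\tau(x)$ for all sorted patterns $x$. By Lemma~\ref{lem:stab}, deleting $o(|G_i|)$ further edges gives an $\eta(\tau)$-realisation of $\tau$ for almost all $i$. This contradicts the choice of $G_i$.
\end{proof}

As in~\cite{AF}, a finite list of representatives now gives constant running time.

\begin{corollary}\label{cor:learn}
Let $\epsilon$ and $\eta(\cdot)$ be as in Theorem~\ref{thm:main}. There is a constant time algorithm which, given query access to $G\in\CC$ but not $|G|$, does the following with probability at least $9/10$. If $|G|<n_0$, it outputs $G$. Otherwise it outputs a template $\tau$ from a fixed finite list, such that $G$ becomes an $\eta(\tau)$-realisation of $\tau$ after deleting at most $\epsilon|G|$ edges.
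\end{corollary}
\begin{proof}
With constantly many samples we can decide, with any fixed confidence, whether $G$ has $n_0$ distinct vertices, and read all of $G$ if it does not. For the other case, fix finitely many $H\in\CC$ with $|H|\ge n_0$ whose vectors $\dv_q(H)$ form a $\lambda/3$-net for the vectors of all such graphs. Store these vectors and the templates from Theorem~\ref{thm:main}. Estimate $\dv_q(G)$ within $\lambda/3$, and output the template of the nearest stored vector. That vector is within $\lambda$ of $\dv_q(G)$.
\end{proof}

\begin{definition}[Scale invariance]
A property $\PP$ is \emph{scale-invariant} on $\CC$ if for every $\epsilon$ there is a $\delta>0$ such that for every template $\tau$ there is an $\eta>0$ for which the following holds. If $G,H\in\CC$ are $\eta$-realisations of $\tau$ with $|G|=|H|$, and $H$ is $\delta$-close to $\PP\cap\CC$, then $G$ is $\epsilon$-close to $\PP$.
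\end{definition}

\begin{theorem}\label{thm:char}
A property is testable on $\CC$ if and only if it is scale-invariant on $\CC$.
\end{theorem}
\begin{proof}
Suppose $\PP$ has an $\epsilon$-tester. By (P3), its decision can be made from $n$ and the pattern of one scheme, say of length $q$. Put $\delta=1/(20q)$. Given $\tau$, use Lemma~\ref{lem:generic} to choose $\eta$ such that the patterns of this scheme in any two $\eta$-realisations have total variation distance at most $1/10$. Let $G,H$ be as in the definition. By Lemma~\ref{lem:runs}.2, the tester accepts $H$ with probability at least $2/3-1/10$. So it accepts $G$ with probability at least $2/3-1/5>1/3$, and $G$ is $\epsilon$-close to $\PP$.

Conversely, let $\PP$ be scale-invariant. Take $\delta\le\epsilon/2$ and $\eta(\cdot)$ from the definition, applied to $\epsilon/2$. Take $q,n_0,\lambda$ from Theorem~\ref{thm:main}, applied to $\delta$ and $\eta(\cdot)$. On an input $G$ with $n$ vertices, the tester has three steps.
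\begin{enumerate}
\item If $n<n_0$, read $G$ with confidence $9/10$, decide membership in $\PP$ and stop.
\item Estimate $\dv_q(G)$ within $\lambda/2$, with confidence $9/10$.
\item Accept if and only if the estimate is within $\lambda/2$ of $\dv_q(H)$ for some $H\in\PP\cap\CC$ with $|H|=n$.
\end{enumerate}
Assume that the estimate is accurate. If $G\in\PP$, the tester accepts. If the tester accepts because of $H$, then $\|\dv_q(G)-\dv_q(H)\|_1\le\lambda$. So deleting at most $\delta n$ edges from each of $G$ and $H$ gives $\eta(\tau)$-realisations $G',H'\in\CC$ of one template $\tau$. As $H'$ is $\delta$-close to $\PP\cap\CC$, the graph $G'$ is $\epsilon/2$-close to $\PP$. Thus $G$ is $\epsilon$-close to $\PP$.
\end{proof}

If $\CC$ has bounded degree and $\eta$ is small, an $\eta$-realisation in $\CC$ has no hubs. It is a disjoint union of fixed graphs in nearly fixed proportions, so two realisations with the same number of vertices are $O(\eta)$-close. Hence every property is scale-invariant, and we recover the theorem of Newman and Sohler for inputs from a hyperfinite class. In contrast, the property that all degrees are powers of two is not testable on forests. In Example~\ref{ex:stars}, compare stars with $2^k$ leaves to stars with $3\cdot2^k$ leaves. The latter forest has distance at least $n/8$ from the property.

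\begin{theorem}\label{thm:param}
For a Lipschitz parameter $f$, the following are equivalent.
\begin{enumerate}
\item $f$ is estimable on $\CC$.
\item $f$ is estimable on $\CC$ in constant time.
\item For every template $\tau$ and every $\epsilon$ there is an $\eta>0$ such that the values $f(G)/|G|$ of any two $\eta$-realisations of $\tau$ in $\CC$ differ by at most $\epsilon$.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume 1, and take an estimator with error $\epsilon/2$. By (P3) and Lemma~\ref{lem:generic}, for small $\eta$ its outputs on two $\eta$-realisations have total variation distance less than $1/3$. So some output is correct for both, which gives 3. Assume 3, and choose $\eta(\tau)$ for the error $\epsilon/3$. Run the algorithm of Corollary~\ref{cor:learn} with $\epsilon/3$. For each template $\tau$ in its list, store $f(H)/|H|$ to precision $\epsilon/3$ for one $\eta(\tau)$-realisation $H\in\CC$, and do the same for each small graph. Returning the stored value proves 2. Finally, 2 implies 1.
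\end{proof}

We now verify the criterion for a large family of parameters.

\begin{theorem}\label{thm:hered}
Let $\PP$ be a hereditary property that contains arbitrarily large graphs, and whose members have bounded degeneracy. Then $\dist(\cdot,\PP)$ is estimable on $\CC$ in constant time.
\end{theorem}
\begin{proof}
Let $d$ bound the degeneracy. As $\PP$ has members of every size, $f=\dist(\cdot,\PP)$ is Lipschitz and $f(G)\le\|G\|+d|G|$. Fix a template $\tau$, and let $z$ be the limit inferior of $f(G)/|G|$ over the $\eta$-realisations as $\eta\to0$. Let $G_i=\tau[S_i]$ realise $\tau$ with $f(G_i)/|G_i|\to z$. Let $G_i^\circ\in\PP$ arise from $G_i$ by $f(G_i)$ modifications. By Theorem~\ref{thm:param}, it suffices to show that $f(H)/|H|\le z+O(\eta)$ for every $\eta$-realisation $H=\tau[S]$. We keep $H$ fixed while $i$ grows.

For each $t\in T$ fix a leaf $\ell(t)$ below $t$. Define a random map $\psi\colon S\to S_i$ that takes the root to the root. Given $\psi(s)$, map the children of $s$ independently. A child of type $t$ goes to a child $u$ of $\psi(s)$ of type $t$, chosen with probability proportional to $N_{\ell(t)}(u)$. By (R2), each choice has probability $o(1)$. So with probability $1-o(1)$ the map $\psi$ is injective, and it identifies $H$ with an induced subgraph of $G_i$. The same vertices induce a graph $H^\circ\in\PP$ in $G_i^\circ$. We bound the expected number of pairs on which $H$ and $H^\circ$ differ.

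\emph{Two hubs at comparable nodes.} There are only $O(\eta)|H|$ such pairs.

\emph{Two vertices at incomparable nodes.} They are not adjacent in $H$. Given the image of the lowest common ancestor, their images are independent, and each takes any given value with probability $o(1)$. As $G_i^\circ$ has an orientation with out-degrees at most $d$, the images are adjacent in $G_i^\circ$ with probability $o(1)$.

\emph{A vertex at a leaf, and a vertex at the same leaf or at an ancestor.} For a leaf $u$ of $S_i$, let $e(u)$ be the number of modified pairs of this form at $u$. Then $\sum_u e(u)\le f(G_i)$. By (R1), a child $u$ of $\psi(s)$ is chosen with probability $(1+o(1))N_\ell(u)/N_\ell(\psi(s))$, for every leaf $\ell$ below its type. These ratios telescope. So a leaf of $S$ of type $\ell$ is mapped to a given leaf of that type with probability $(1+o(1))/N_\ell(S_i)$, where $N_\ell(S_i)$ is the value of $N_\ell$ at the root of $S_i$. By (R1) at the two roots, $N_\ell(S)/N_\ell(S_i)\le(1+O(\eta)+o(1))|H|/|G_i|$. Hence these pairs contribute at most $(1+O(\eta)+o(1))\,|H|\,f(G_i)/|G_i|$.

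Adding the three bounds and taking the limit gives $f(H)\le(z+O(\eta))|H|$.
\end{proof}

\begin{corollary}\label{cor:minor}
On every proper minor-closed class $\CC$, every hereditary property is testable in constant time. The distance to any monotone property with arbitrarily large members, and the size of a maximum cut, are estimable in constant time.
\end{corollary}
\begin{proof}
If $\PP$ is hereditary, then $\PP\cap\CC$ is hereditary and has bounded degeneracy. If its members have bounded size, reject all large inputs and read the small ones. Otherwise estimate $\dist(G,\PP\cap\CC)$ by Theorem~\ref{thm:hered}. This distance is $0$ if $G\in\PP$, and it is always at least $\dist(G,\PP)$. If $\PP$ is monotone, the two distances are equal, because insertions never help. The size of a maximum cut is the distance to the edgeless graphs minus the distance to the bipartite graphs.
\end{proof}

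Our last result concerns arbitrary properties in the \emph{adjacency list model}. Here the vertices are $1,\dots,n$, and a tester may ask for the degree or for the $j$th neighbour of any vertex.

\begin{theorem}[$\ast$]\label{thm:list}
The following hold in the adjacency list model.
\begin{enumerate}
\item On a proper minor-closed class, every property has, for every fixed $\epsilon$, an $\epsilon$-tester that makes $o(n)$ queries.
\item For every $a>0$ there are an $\epsilon>0$ and a property of graphs of tree-width at most two, such that every $\epsilon$-tester for it on these graphs makes at least $n^{1-a}$ queries for infinitely many~$n$.
\end{enumerate}
\end{theorem}

\appendix
\section{Proofs of Section~\ref{sec:prelim}}
\begin{proof}[Proof of Lemma~\ref{lem:runs}]
(Proof of 1.) A query at $*$ returns $v$ with probability $1/n$. If the bound holds for $v_{\pi(j)}\ne *$, then step $j$ traverses a given edge in a given direction with probability at most $1/n$. Summing over the edges at $v$ gives the bound for $v_j$.

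(Proof of 2.) By passing through the graph of the common edges, we may assume $G'\subseteq G$. Let the run in $G'$ copy the run in $G$ until the latter uses a deleted edge, and let it proceed independently from that query on. This is a coupling. By the proof of 1, each step uses a deleted edge with probability at most $2\delta$.

(Proof of 3.) Let $K$ be what remains of $G\in\CC$. Simulate a neighbour query in $K$ by $L$ queries in $G$. Take the first answer obtained through an edge of $K$, or $\bot$ if there is none. The simulation is exact unless all $L$ attempts fail at a vertex that is not isolated in $K$. By 1 and the inequality $y(1-y)^L\le1/L$, this happens in a run of length $q$ with probability at most
\[q\sum_{v:\ \deg_K v>0}\frac{\deg_K v}{n}\Bigl(1-\frac{\deg_K v}{\deg_G v}\Bigr)^{L}\le q\sum_v\frac{\deg_G v}{nL}\le\frac{2q\Delta}{L}.\]
The outcome of the simulation is a function of the coloured pattern of a fixed scheme in $G$. So it has the same limit distribution for both sequences. Now let $L$ grow.
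\end{proof}

\section{Proofs of Section~\ref{sec:templates}}
In both proofs we omit the index $i$ and write $n$ for the number of vertices. Statements are meant for almost all $i$, and $o(1)$ terms are uniform over the nodes or vertices concerned.

\begin{proof}[Proof of Lemma~\ref{lem:reg}]
Delete at most $\epsilon n/2$ edges to reach tree-depth at most $k$. Add a new root $o$ to a witnessing forest, and call the resulting tree $R$. In Steps 1 and 2 we only discard vertices together with all their descendants. Discarding $z$ vertices in this way removes at most $kz$ edges. Choose $\theta>0$ with $k(2^k+3k)\theta\le\epsilon/4$.

\emph{Step 1: separating the scales.}
Let $n(v)$ be the number of vertices of $G$ below $v$ in $R$. For $v\ne o$ with parent $u$, let $r(v)=n(v)/n(u)$. The function
\[\mu(x)=\lim\frac1n\sum_{v:\ r(v)\ge x}n(v)\qquad(x>0)\]
is monotone and at most $k$. Choose $x_0>0$ with $\mu(x_0)>\sup\mu-\theta$. If $\xi=\xi_i$ tends to $0$ slowly enough, the vertices with $\xi\le r(v)<x_0$ satisfy $\sum n(v)\le\theta n$. Discard their subtrees. Then go through the levels of $R$ from the bottom, and discard the subtree of every $v\ne o$ that has already lost more than half of its vertices. Each level at most doubles the loss, so at most $2^k\theta n$ vertices are discarded. Every remaining $v$, including $o$, retains at least $n(v)/2$ vertices.

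Contract each remaining $v$ with $r(v)\ge x_0$ into its parent. This gives a tree $S$, whose nodes carry bags of vertices of $G$. A vertex has at most $1/x_0$ children with $r(v)\ge x_0$, so the bags have bounded size. Let $n'(s)$ be the number of vertices in bags below $s$. Every child $s'$ of $s$ satisfies
\begin{equation}\label{eq:small}
n'(s')\le2\xi\,n'(s).
\end{equation}
In particular $n'(s)\ge1/(2\xi)$ for inner nodes, and so their bags contain $o(n)$ vertices in total. Delete the $o(n)$ edges between these vertices. Now every edge has an end in the bag of a leaf, and its ends lie at comparable nodes.

\emph{Step 2: rounding the proportions.}
Order each bag. Going through the levels of $S$ from the bottom, we give each node a \emph{kind}, from a finite set that does not depend on $i$. The kind of a leaf consists of the sizes of the bags on its path to the root, and the ordered graph induced by them.

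Let $s$ be an inner node, and let $Y$ be the set of possible kinds on the next level. Let $M$ be the current number of vertices in the subtrees of the children of $s$, and let $y_\chi M$ of them belong to children of kind $\chi\in Y$. Each earlier round retains at least half of every subtree that it processes. So by~\eqref{eq:small}, each child accounts for $o(M)$ vertices. Round $(1-\theta)y_\chi$ down to a multiple $y'_\chi$ of $\theta/|Y|$. Discard children of kind $\chi$ with their subtrees, so that $(y'_\chi+o(1))M$ vertices remain in them, and none if $y'_\chi=0$. This discards a fraction between $\theta-o(1)$ and $2\theta+o(1)$ of the $M$ vertices. The kind of $s$ is the vector $(y'_\chi)_{\chi\in Y}$. Altogether, Step 2 discards at most $3k\theta n$ vertices, and the last round discards $\Omega(n)$.

The root has the same kind for almost all $i$. Let the type of a node be the sequence of kinds on its path from the root. The types form a fixed finite tree $T$, and the kinds of the leaves define a graph $B$ satisfying (T1). The remaining graph is the graph of the expansion $S$. By induction from the leaves, for every $\ell$ below $\bar s$, the number $N_\ell(s)$ is $c(\bar s,\ell)+o(1)$ times the number of remaining vertices below $s$, where $c(\bar s,\ell)>0$ is a constant. Let $w(\ell)$ be this constant for the root. Summing over the nodes of type $t$ shows that $c(t,\ell)/c(t,\ell')=w(\ell)/w(\ell')$. This gives (R1) with $\eta=o(1)$, and~\eqref{eq:small} gives (R2).

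\emph{Step 3: connectivity.}
Remove the isolated hubs from $B$, and discard their $o(n)$ copies. Treat the nodes $t\in T$ other than the root from the bottom up, so that $B^{t'}$ is already connected for all children $t'$ of $t$. Replace $t$ by one node for each component of $B^t$ that meets $B_t$, and split $B_t$ accordingly. Attach each child of $t$ to the node of its component, or to the parent of $t$ if that component misses $B_t$. If $t$ is a leaf, all new leaves inherit its weight. Perform the same operation at every node of type $t$ in $S$. This does not change the graph of the expansion, and it preserves (T1), (R1) and (R2). At the end (T2) holds.

Finally, return all discarded vertices as isolated vertices, each at its own child of the root. The number of discarded vertices and the number of retained vertices are both $\Theta(n)$. So these new leaves form an idle type with a suitable positive weight. We have deleted at most $(3\epsilon/4+o(1))n$ edges.
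\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stab}]
\emph{Step 1: typical vertices.}
Let $y$ be a sorted pattern started from one vertex, and let $p_v(y)$ be its probability when started from $v$. By Lemma~\ref{lem:generic}, in an $\eta$-realisation all vertices $v$ of a light sort $b$ have $p_v(y)=p_b(y)+O(\eta)$, for a constant $p_b(y)$. By (P2), the quantity
\[\frac1n\sum_{v\text{ of sort }b}\bigl(p_v(y)-p_b(y)\bigr)^2\]
is a fixed linear combination of sorted pattern probabilities. It tends to $0$ on sequences that realise $\tau$, and hence also for $K$. Similarly, only $o(n)$ vertices of $K$ have the sort of a hub. By diagonalising over $y$, we find a set of $n-o(n)$ \emph{typical} vertices of $K$, all of light sorts, on which $p_v(y)-p_b(y)$ tends to $0$ uniformly, for each $y$.

\emph{Step 2: recovering the tree.}
For a walk $W$ in $B$, a \emph{$W$-walk} is a random walk conditioned on having the sequence of sorts $W$. For $t\in T$, let $A_t$ be the union of the bags of $t$ and its ancestors. Let $u$ be a vertex of sort $b\in B_t$, and let $a\in A_t$. We define an \emph{$a$-search} from $u$ as follows. If $a\in B_{t'}$ and $t'$ is not the root, it is a $W$-walk from $u$, for a fixed path $W$ from $b$ to $a$ in $B^{t'}$. If $a$ is in the bag of the root, it is a $W$-walk from $*$, for a fixed $W=(*,b',a)$ with $b'$ adjacent to $a$. Let $\up_a(u)$ be the vertex at which the search ends with probability greater than $1/2$, if there is one. Note that $\up_b(u)=u$ for light $b$.

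In the graph of an expansion, a walk with sorts in $B^{t'}$ stays below one node of type $t'$. So there an $a$-search from $u$ always ends at the unique vertex of sort $a$ at the node of $u$ or at an ancestor. Moreover, the sequence of sorts of any fixed walk in $B$ has positive limit probability. Conditional probabilities for searches from typical vertices of $K$ therefore converge to their values in realisations. For a typical $v$ with sort in $B_\ell$ we obtain three facts.

(i) \emph{For $a\in A_\ell$, the $a$-search from $v$ ends at $\up_a(v)$ with probability $1-o(1)$.} Indeed, two independent searches end at the same vertex with probability $1-o(1)$.

(ii) \emph{If $a\in B_t\subseteq A_\ell$ and $a'\in A_t$, then $\up_{a'}(\up_a(v))=\up_{a'}(v)$.} This is clear if $a'$ is in the bag of the root. Otherwise let $W$ be the concatenation of the two paths. By comparison with independent searches, the $W$-walk from $v$ reaches $\up_a(v)$ after the first path, and $\up_{a'}(v)$ after the second, with probability $1-o(1)$. Given the first event, its second part is an $a'$-search from $\up_a(v)$.

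(iii) \emph{For $b'\in B_\ell$, the neighbours of $\up_{b'}(v)$ are exactly the vertices $\up_a(v)$ with $ab'\in E(B)$.} Indeed, a $b'$-search followed by one unconditioned step ends at each of these vertices with probability $1/\deg_B b'+o(1)$. So they are neighbours, and the degree is $\deg_B b'$. If $b'$ is isolated in $B$, the step returns $\bot$ with probability $1-o(1)$, and so the vertex is isolated.

Define an expansion $S$. Its nodes of type $t$ are the tuples $s=(\up_a(v))_{a\in A_t}$, for the typical vertices $v$ with sort in $B^t$. The parent of a tuple is its restriction. By (ii), for $a\in B_t$ the entry $s_a$ determines $s$. So $(s,a)\mapsto s_a$ is injective, and by (iii) it embeds $\tau[S]$ in $K$. The image contains all typical vertices and all their edges. By (S2), it misses only $o(n)$ edges, and we delete these. By Lemma~\ref{lem:runs}.2 the hypothesis of the lemma still holds. From now on, `typical' refers to Step 1 for the new graph.

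\emph{Step 3: (R1) holds on average.}
Put $x_\ell(s)=N_\ell(s)/w(\ell)$. We show that for all $t\in T$ and all leaves $\ell,\ell'$ below $t$,
\begin{equation}\label{eq:avg}
\sum_{s\text{ of type }t}|x_\ell(s)-x_{\ell'}(s)|=o(n).
\end{equation}
For the root, this follows from the distribution of the sort of a random vertex. For the other nodes we use induction from the leaves. If $\ell$ and $\ell'$ are below the same child of $t$, then~\eqref{eq:avg} follows from the triangle inequality.

Suppose next that $b\in B_\ell$ and $b'\in B_{\ell'}$ are adjacent to the same hub $a\in B_t$. Let $s$ have type $t$, and suppose that a typical vertex of sort $b$ or $b'$ lies below $s$. A walk from this vertex continues with the sorts $a,b$ and with the sorts $a,b'$ with probabilities in the ratio $N_\ell(s):N_{\ell'}(s)$. By typicality, $x_\ell(s)=(1+o(1))x_{\ell'}(s)$. The other nodes $s$ of type $t$ have only $o(n)$ leaves of types $\ell$ and $\ell'$ below them in total. So~\eqref{eq:avg} holds for this pair too. Since $B^t$ is connected, any two leaves below $t$ are linked by a chain of pairs of these two forms.

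\emph{Step 4: (R2) holds on average.}
Let $t'$ be a child of $t$. Choose a hub $a\in B_t$, with $a=*$ if $t$ is the root, that has a neighbour $b\in B_\ell$ for some $\ell$ below $t'$. Choose a path $W$ in $B^{t'}$ from $b$ to $B_{t'}$. Consider the following event for a run. A random vertex $v$ has sort $b$; a step from $v$ reaches sort $a$ (omitted if $a=*$); a query at that hub returns a vertex $v'$ of sort $b$; and walks from $v$ and $v'$ both follow $W$ and end at the same vertex. This is impossible for a generic run. So it has probability $o(1)$ in our graph.

Now choose $v$ uniformly among the vertices of sort $b$ in $\tau[S]$. Let $s$ and $s'$ be the nodes of types $t$ and $t'$ on its path to the root, and choose $v'$ uniformly among the vertices of sort $b$ below $s$. Then $v'$ is uniform as well, so both are typical with probability $1-o(1)$. For a typical pair, the run produces $(v,v')$ and all the prescribed sorts with at least a constant times the probability of choosing $(v,v')$. If $v'$ is below $s'$, the two walks then end at the same vertex. Hence
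\begin{equation}\label{eq:fine}
\mathbb E_v\bigl[N_\ell(s')/N_\ell(s)\bigr]=\Pr[v'\text{ is below }s']=o(1).
\end{equation}

\emph{Step 5: cleaning.}
Fix $\zeta\in(0,1]$. By~\eqref{eq:avg}, only $o(n)$ leaves lie below nodes that violate (R1) with parameter $\zeta$. If a node $s'$ and its parent $s$ both satisfy (R1), then the ratios $N_\ell(s')/N_\ell(s)$ for different $\ell$ agree within a factor $4$. So by~\eqref{eq:fine}, only $o(n)$ leaves lie below nodes that violate (R2). Now let $\zeta$ tend to $0$ so slowly that at most $\zeta^{h+1}n$ leaves lie below violating nodes, where $h$ is the height of $T$.

Discard the subtrees of the violating nodes. Then, from the bottom up, discard the subtree of every node other than the root that has lost more than a $\zeta$ fraction of its leaves. Each level multiplies the loss by at most $1/\zeta$, so at most $\zeta n$ leaves are discarded. At a remaining node, each $N_\ell(s)$ was at least a constant fraction of all leaves below $s$, and so it has changed by a factor $1-O(\zeta)$. What remains is thus an $O(\zeta)$-realisation. Every edge has a light end, so we have lost $o(n)$ edges. The $o(n)$ vertices outside this realisation are now isolated, and we add them as leaves of the idle type.
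\end{proof}

\section{Proofs of Section~\ref{sec:main}}
\begin{proof}[Proof of Theorem~\ref{thm:list}]
(Proof of 1.) We use the partition oracle of~\cite{KSS}. For a proper minor-closed class, a degree bound $D$ and $\epsilon>0$, it has the following guarantee, with a constant $Q$. For every $n$-vertex member of degree at most $D$, each random seed determines a partition into connected parts of size at most $Q$. The part of a given vertex is found with at most $Q$ queries. With probability at least $2/3$, at most $\epsilon n$ edges join different parts.

Fix $\zeta>0$. For large $n$, we use $\zeta n+O(1)$ queries to find, with probability at least $3/5$, a graph that is $5\epsilon$-close to the input $G$. Computing its distance to the property, and taking a majority over a constant number of repetitions, gives an $11\epsilon$-tester. This suffices, as $\epsilon$ and $\zeta$ are arbitrary.

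Let $D_0$ be given by (S3), and choose each $D_{j+1}$ sufficiently large in terms of $D_j$, $\epsilon$ and $\zeta$. For one of the first $\lceil4\Delta/\epsilon\rceil$ intervals $(D_j,D_{j+1}]$, the degrees in that interval sum to at most $\epsilon n/2$. By sampling constantly many degrees we find, with probability at least $0.99$, an interval $(D,D']$ among these for which the sum is at most $\epsilon n$. Let $X$ be the set of vertices of degree greater than $D'$, so $|X|\le2\Delta n/D'$. Apply the partition oracle to the subgraph induced by the vertices of degree at most $D$. Let $G_0$ be the spanning subgraph of $G$ that keeps the edges inside parts and the edges from parts to $X$. If the oracle succeeds, $G_0$ is $3\epsilon$-close to $G$.

The \emph{class} of a part is its isomorphism type together with its edges to $X$, where the vertices of $X$ keep their names. It can be found with $Q'$ queries, where $Q'$ depends only on $D$ and $\epsilon$. The parts have $O(|X|+1)$ different neighbourhoods in $X$, by the following standard argument (cf.~\cite{Gaj}). As long as possible, contract a part into a neighbour in $X$ so as to create a new edge within $X$. The graph on $X$ is a minor of $G$, and so it has bounded degeneracy. Hence there are $O(|X|)$ contractions, and the neighbourhood of each remaining part is one of $O(|X|+1)$ cliques. It follows that there are at most $c(|X|+1)$ classes, where $c$ does not depend on $D'$.

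Consider the distribution of the class of the part of a random vertex, with one additional value for the vertices in no part. Take $\lfloor\zeta n/Q'\rfloor$ samples. The expected $\ell_1$-error of an empirical distribution is at most the square root of the ratio between the support size and the number of samples. For $D'$ and $n$ large enough, the error is thus at most $\epsilon/D$ with probability at least $0.99$. Output any $n$-vertex graph, consisting of parts with degrees at most $D$ attached to an independent set of named vertices, whose distribution is within $\epsilon/D$ of the empirical one. The graph $G_0$ is a candidate. For any two candidates, the parts can be matched class by class, except for parts with at most $2\epsilon n/D$ vertices in total. So the output is $2\epsilon$-close to $G_0$.

(Proof of 2.) Fix a small $\xi\in(0,1]$, and let $k$ be large. Put $d_1=4$, $d_{j+1}=\lceil(1+\xi)d_j\rceil$ and $L=d_{2k}$. For $x\in\{0,1\}^k$ we define a graph $W_x$. It has a \emph{centre}, and $k$ \emph{levels}. Level $j$ consists of $\lceil L/d\rceil$ vertices, where $d=d_{2j-x_j}$, and each of them is joined to the centre by $d$ new paths of length two. So each level has between $L$ and $2L$ paths. Add isolated vertices until $W_x$ has $m=3kL$ vertices. Removing the centre leaves a forest, so the tree-width is at most two.

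Let $M=\lfloor2^{k/6}\rfloor$. By the Gilbert--Varshamov bound there are $2M$ words $x(r,b)\in\{0,1\}^k$, for $1\le r\le M$ and $b\in\{0,1\}$, any two of which differ in at least $k/4$ positions. For $z\in\{0,1\}^M$, let $G_z$ be the disjoint union of the graphs $W_{x(r,z_r)}$. It has $n=mM$ vertices. We claim that if $z$ and $z'$ differ in $u$ positions, then
\begin{equation}\label{eq:far}
\dist(G_z,G_{z'})\ge\xi mu/48 .
\end{equation}

Place both graphs on the same vertex set in any way, and let $e(v)$ count the pairs at $v$ on which they differ. Consider one of the $u$ graphs $W_x$ in $G_z$ whose word is not used in $G_{z'}$, and let $c$ be its centre. It suffices to show that $e$ sums to at least $\xi kL/8=\xi m/24$ over $W_x$. If $c$ is not a centre of $G_{z'}$, then $e(c)\ge(k-1)L$. Otherwise $c$ is the centre of some $W_y$ with $y\ne x$. Let $x_j\ne y_j$, and let $v$ be a vertex on level $j$ of $W_x$, of degree $d$. If $v$ lies in the component of $c$ in $G_{z'}$, its degree there is $2$ or some $d_{j'}\ne d$, and so $e(v)\ge\xi d/2$. If it does not, each of its $d$ paths to $c$ has lost an edge, and the middle vertices of these paths have $e\ge1$. So each of at least $k/4$ levels contributes at least $\xi L/2$. This proves~\eqref{eq:far}.

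By~\cite{GGR}, there are an $\epsilon_0>0$ and sets $Z_M\subseteq\{0,1\}^M$ such that $\Omega(M)$ bit queries are needed to distinguish the members of $Z_M$ from the words at Hamming distance more than $\epsilon_0M$ from $Z_M$. Let $\PP$ consist of the graphs isomorphic to some $G_z$ with $z\in Z_M$, for all large $k$. Different $k$ give different $n$. Number the vertices of $G_z$ in $M$ blocks of size $m$. Then each query to $G_z$ can be answered by reading one bit of $z$. By~\eqref{eq:far}, a tester for $\PP$ with $\epsilon=\xi\epsilon_0/48$ needs $\Omega(M)$ queries. Finally, $L=O_\xi((1+\xi)^{2k})$, so $m\le2^{4\xi k}$ for large $k$, and $M\ge n^{1-O(\xi)}$. Choosing $\xi$ small in terms of $a$ completes the proof.
\end{proof}

\end{document}
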